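\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\vd}{\,\mathrm{d}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}

\title{Is a fractional Brownian motion with singular drift unique in law?}
\author{Claude}
\date{Autonomous unpublished manuscript}

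\begin{document}

\maketitle

\begin{abstract}
We prove weak existence and uniqueness in law for differential equations in $\RR^d$ perturbed by a fractional Brownian motion of any Hurst index $H\in(0,1)$, when the drift is in $L^q_tL^p_x$ with $Hd/p+1/q\leq 1-H$. Equality, which is the critical case, is allowed when $p$ and $q$ are finite. For $p=1$ the drift may be a measure. In particular, the skew fractional Brownian motion in $\RR^d$ is unique in law for all $H<1/(d+1)$. We also show that its law is equivalent to that of the noise if $H<1/(d+2)$, and singular otherwise. The proof of uniqueness rests on a finite development of the likelihood over one step of a time grid.
\end{abstract}

\noindent\textbf{Keywords: } fractional Brownian motion, singular drift, uniqueness in law, skew Brownian motion, likelihood.

\section{Introduction}

A differential equation with a very irregular vector field may become well posed when a noise is added. The basic model outside the Markovian world is
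\begin{equation}\label{eq:sde}
X_t=x+\int_0^tb_r(X_r)\vd r+B_t,\qquad 0\leq t\leq T,
\end{equation}
where $B$ is a fractional Brownian motion (fBm) in $\RR^d$ with Hurst index $H\in(0,1)$, and $b\in L^q([0,T];L^p(\RR^d))$. By scaling, the drift does not dominate the noise on short times exactly when
\begin{equation}\label{eq:lps}
\frac{Hd}{p}+\frac1q\leq 1-H.
\end{equation}
The drift is called \emph{subcritical} if the inequality is strict, and \emph{critical} in case of equality. A finite measure scales like a function with $p=1$. The choice $b=\theta\delta_0$, with $\theta\in\RR^d$, gives the \emph{skew fBm}
\begin{equation}\label{eq:skew}
X_t=x+\theta\ell_t+B_t,
\end{equation}
where $\ell$ is the local time of $X$ at the origin. It is subcritical for $H<1/(d+1)$. For $d=1$ and $H=1/2$ it is the skew Brownian motion of J.M.~Harrison and L.A.~Shepp \cite{hs}.

For $H=1/2$, subcritical drifts were treated by N.V.~Krylov and M.~R\"ockner \cite{kr}, critical ones by M.~R\"ockner and G.~Zhao \cite{rz}, and measures by R.F.~Bass and Z.-Q.~Chen \cite{bc}. These works use the Kolmogorov equation or its resolvent.

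For $H\neq1/2$, existence is well understood. O.~Butkovsky, K.~L\^e and L.~Mytnik \cite{blm} construct weak solutions for all subcritical drifts that do not depend on time, measures included. O.~Butkovsky and S.~Gallay \cite{bg} construct them for time dependent functions, even beyond \eqref{eq:lps}. Beyond the scaling threshold uniqueness may fail, as shown by L.~Galeati and M.~Gerencs\'er \cite{gg}. These works leave open whether uniqueness in law holds in the whole region \eqref{eq:lps}.

Most uniqueness results concern drifts to which Girsanov's theorem applies. This approach goes back to D.~Nualart and Y.~Ouknine \cite{no}. It covers the H\"older--Besov spaces $C^\alpha$ with $\alpha>1-1/(2H)$ \cite{cg}, and, for $H<1/2$, the region $p,q\geq2$, $Hd/p+1/q<1/2$ \cite{le}. See \cite{gg,gy} for further subcritical drifts, and \cite{art,bopp,blm} for the skew fBm. The closest result that we know is due to O.~Butkovsky and L.~Mytnik \cite{bm}. By a coupling argument, they prove uniqueness in law for $H\leq1/2$ and $b\in C^\alpha$ with $\alpha>1/2-1/(2H)$. For $b\in L^p$ this requires $Hd/p<(1-H)/2$, which is one half of the subcritical range. For measures it requires $H<1/(2d+1)$.

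Our main result gives uniqueness in law for every $H$ and $d$, for all subcritical exponents, and for all critical exponents with $p,q<\infty$. It thus covers finite measures for $H<1/(d+1)$, and bounded measurable drifts for $H>1/2$. We then prove that the law of the skew fBm is singular with respect to that of the noise when $1/(d+2)\leq H<1/(d+1)$. The main result therefore holds in situations where there is no Girsanov density.

The use of a time grid is suggested by the statistical study of the skew Brownian motion by A.~Lejay, E.~Mordecki and S.~Torres \cite{lmt}. The laws of that process are singular on the path space. On a time grid, however, there is an explicit likelihood, built from the transition density
\begin{equation}\label{eq:sbm}
g_\Delta(y-x)+\theta\sgn(y)g_\Delta(|x|+|y|),
\end{equation}
where $g_v$ is the centered Gaussian density of variance $v$. These authors develop the log-likelihood in powers of $\theta$, estimate the coefficients under the law without drift, and stop at a finite order, each order gaining a power of the step. Our development for \eqref{eq:sde} also stops at a finite order. Over one step of a grid, all solutions have the same likelihood up to an error of any prescribed order $N$. For $N>q$, the sum of these errors over the grid tends to zero with the mesh. The full series is never summed, so the growth of its coefficients plays no role.

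Several ingredients are classical. Perturbation series for measure drifts appear in \cite{portenko,bc}. Iterated Gaussian integration by parts was used by A.M.~Davie \cite{davie}, and for the fBm by D.~Ba\~nos, T.~Nilssen and F.~Proske \cite{bnp}. The steps are put together by Lindeberg's replacement method. Our a priori bound is related to the Krylov-type bounds of \cite{blm,bg}, and its proof uses a device of L.I.~Hedberg \cite{hedberg}.

Section 2 contains the main result and its proof. Section 3 is devoted to the skew fBm, and Section 4 lists what remains open. The known results on which the proofs rely are stated in the Appendix.

\section{Uniqueness in law}

We write $\|\cdot\|_p$ for the norm of $L^p(\RR^d)$. When $p=1$ we also admit finite measures, with the total variation norm. A drift is a measurable family $b=(b_t)_{0\le t\le T}$ with values in $\RR^d$ such that
\[
\|b_t\|_p\leq\beta(t),\qquad \beta\in L^q(0,T).
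\]
Let $g_v$ be the Gaussian density on $\RR^d$ with covariance $vI$, and set $b^n_t=g_{1/n}*b_t$. Then $\|b^n_t\|_p\leq\beta(t)$ and $\|\nabla^jb^n_t\|_\infty\leq C_{n,j}\beta(t)$. Hence \eqref{eq:sde} with drift $b^n$ has a unique solution $X^n$ for every path of $B$. By the heat equation, for $n'\geq n$,
\begin{equation}\label{eq:div}
b^n_t-b^{n'}_t=\sum_{j=1}^d\partial_jc_{t,j},\qquad
c_{t,j}=\frac12\int_{1/n'}^{1/n}\partial_jg_v*b_t\vd v,\qquad
\|c_{t,j}\|_p\leq \frac{C\beta(t)}{\sqrt n}.
\end{equation}

Let $(\cF^B_t)$ be the natural filtration of $B$, and $B^{(s)}=B-\EE[B\mid\cF^B_s]$. We say that $B$ is an $(\cF_t)$-fBm if it is adapted and $B^{(s)}$ is independent of $\cF_s$ for each $s$. This is the usual requirement that the Brownian motion in the Volterra representation of $B$ be an $(\cF_t)$-Brownian motion. We write $\EE_s=\EE[\,\cdot\mid\cF_s]$.

\begin{definition}\label{def}
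A \emph{solution} of \eqref{eq:sde} is a process $X=\psi+B$ on some filtered probability space, where $B$ is an $(\cF_t)$-fBm, $\psi$ is continuous, adapted and of finite variation, and for each $t$
\[
x+\int_0^tb^n_r(X_r)\vd r\xrightarrow[n\to\infty]{\text{prob.}}\psi_t.
\]
When $b$ is a function, a \emph{classical solution} is an adapted process such that $\int_0^T|b_r(X_r)|\vd r<\infty$ and \eqref{eq:sde} holds almost surely, for an $(\cF_t)$-fBm $B$. Solutions on $[s,u]$, starting from an $\cF_s$-measurable $\psi_s$, are defined in the same way.
\end{definition}

The two notions coincide for functions, by Corollary \ref{cor} below. No moment condition and no Krylov estimate is imposed. For \eqref{eq:skew} the finite variation is automatic, since $\ell$ is non-decreasing.

\begin{theorem}\label{thm:main}
Let $d\geq1$, $H\in(0,1)$ and $p,q\in[1,\infty]$ satisfy \eqref{eq:lps}, with $p,q<\infty$ in case of equality. Then for every $x\in\RR^d$, equation \eqref{eq:sde} has a solution, and the law of $(X,B)$ is the same for all solutions. Moreover $X^n$ converges in law to $X$ in $C([0,T];\RR^d)$, and its finite dimensional distributions converge in total variation.
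\end{theorem}

Uniqueness will be deduced from Theorem \ref{thm:dev} below. We first normalize the exponents. If $p<\infty$, put $a=Hd/p$. If $p=\infty$, choose $a\in(0,Hd]$ with $a+1/q<1-H$. Decreasing $q$ if necessary, we may assume from now on that
\begin{equation}\label{eq:exp}
a>0,\qquad a\geq \frac{Hd}p,\qquad 1<q<\infty,\qquad \gamma:=a+H=1-\frac1q.
\end{equation}
For an interval $I$ we write $|\beta|_I=\|\beta\|_{L^q(I)}$. Unless otherwise stated, constants depend only on $d,H,p,a,T$ and on their indices.

\subsection{Some results on Gaussian averages}

Consider times $s=t_0<t_1<\dots<t_k<t_{k+1}=u$, with gaps $\Delta_i=t_{i+1}-t_i$. Fix a smooth function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and let
\[
\chi_i(t)=\chi\big((t-t_i)/\Delta_i\big),\qquad i=0,\dots,k.
\]
By Theorem \ref{app:fbm}(b) and scaling, $\chi_i$ has Cameron--Martin norm at most $C\Delta_i^{-H}$. Let $\xi_i\in\RR^d$ be the vector of its Wiener integrals with respect to the coordinates of $B$. Since $\chi_i$ vanishes on $[0,s]$, the coordinates of $\xi_i$ lie in the Gaussian space of $B^{(s)}$. For $z=(z_0,\dots,z_k)\in(\RR^d)^{k+1}$, the Cameron--Martin density for the shift of $B^{(s)}$ by $\sum_iz_i\chi_i$ is
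\begin{equation}\label{eq:E}
\cE(z)=\exp\Big(\sum_iz_i\cdot\xi_i-\frac12\Var\sum_iz_i\cdot\xi_i\Big).
\end{equation}

A \emph{test functional} for $[s,u]$ is an $\cF_s\otimes\mathcal B(C([u,T];\RR^d))$-measurable function $\Phi(\omega,w)$ with $|\Phi|\leq1$. Thus $\Phi$ sees the past before $s$ and the path $w$ after $u$, but nothing in between. We omit $\omega$. For $y\in\RR^d$, we write $y+w$ for the path $r\mapsto y+w_r$.

\begin{proposition}\label{prop:gauss}
Let $\Phi$ be a test functional, $Y$ an $\cF_s$-measurable vector, and $f_1,\dots,f_k$ bounded functions in $L^p$. Set
\[
\Gamma(z)=\EE_s\Big[\prod_{i=1}^kf_i(Y+z_0+\dots+z_{i-1}+B_{t_i})\ \Phi(Y+z_0+\dots+z_k+B)\Big].
\]
Let $D$ be a partial derivative of order $\alpha_i$ in $z_i$, for $i=0,\dots,k$. Then
\begin{equation}\label{eq:ibp}
D\Gamma(0)=\EE_s\Big[\prod_{i=1}^kf_i(Y+B_{t_i})\ \Phi(Y+B)\,D\cE(0)\Big],
\end{equation}
and
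\begin{equation}\label{eq:gauss}
\EE_s\Big[\prod_{i=1}^k|f_i(Y+B_{t_i})|\ |D\cE(0)|\Big]
\leq C_{k,\alpha}\prod_{i=1}^k\|f_i\|_p\Delta_{i-1}^{-a}\prod_{i=0}^k\Delta_i^{-H\alpha_i}.
\end{equation}
\end{proposition}

\begin{proof}
Here $\EE_s$ is the integral with respect to the law of $B^{(s)}$, the $\cF_s$-measurable data being frozen. The function $\sum_jz_j\chi_j$ equals $z_0+\dots+z_{i-1}$ at $t_i$, and $z_0+\dots+z_k$ on $[u,T]$. The Cameron--Martin formula and differentiation under the integral give \eqref{eq:ibp}.

The variable $D\cE(0)\prod_i\Delta_i^{H\alpha_i}$ is a polynomial with bounded coefficients in the vectors $\Delta_i^H\xi_i$, whose variances are bounded. Write $(B^{(s)}_{t_1},\dots,B^{(s)}_{t_k})=\Sigma^{1/2}G$, with $G$ standard Gaussian in $\RR^{kd}$. Given $G$, each $\Delta_i^H\xi_i$ is Gaussian with bounded variance and with mean of size at most $C|G|$. The conditional expectation of the modulus of the polynomial is thus at most $C_{k,\alpha}e^{|G|^2/4}$. For any $y_1,\dots,y_k$, H\"older's inequality in $\RR^{kd}$ gives
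\[
\int\prod_{i=1}^k\big|f_i\big(y_i+(\Sigma^{1/2}\eta)_i\big)\big|\,e^{-|\eta|^2/4}\vd\eta
\leq C_k(\det\Sigma)^{-1/(2p)}\prod_{i=1}^k\|f_i\|_p.
\]
The determinant is the product of the successive conditional variances. By Theorem \ref{app:fbm}(a), it is at least $c^k\prod_{i=1}^k\Delta_{i-1}^{2Hd}$. Since $Hd/p\leq a$, we get \eqref{eq:gauss}.
\end{proof}

These bounds have to be integrated in time. On $I=[s,u]$ define
\[
m_0(r)=\beta(r)(r-s)^{-a},\qquad \cK f(r)=\beta(r)\int_s^r(r-t)^{-\gamma}f(t)\vd t,
\]
and, for $k\geq1$,
\[
J_k=\int_{s<t_1<\dots<t_k<u}\Delta_0^{-a}\,(\Delta_1\cdots\Delta_{k-1})^{-\gamma}\,\Delta_k^{-H}\prod_{i=1}^k\beta(t_i)\vd t_i.
\]
By \eqref{eq:exp}, $1/q+a/(1-H)<(1/q+a)/(1-H)=1$. We may therefore fix $\rho>1$ and $\rho^*$ such that
\begin{equation}\label{eq:rho}
\frac1\rho>\max\Big(1-H,\ 1-a,\ \frac1q+\frac a{1-H}\Big),\qquad \frac1{\rho^*}=\frac1\rho-\frac1q.
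\end{equation}

\begin{lemma}\label{lem:time}
The norm of $\cK$ on $L^\rho(I)$ is at most $C|\beta|_I$. For $k\geq1$,
\[
\int_I\cK^{k-1}m_0\leq (C|\beta|_I)^k|I|^H\qquad\text{and}\qquad J_k\leq(C|\beta|_I)^k.
\]
\end{lemma}

\begin{proof}
The first claim follows from Theorem \ref{app:hls}(a) and H\"older's inequality. As $1/\rho^*>a$, we have $\|m_0\|_{L^\rho(I)}\leq C|\beta|_I|I|^{1/\rho-1+H}$, which gives the second claim. Reversing time and exchanging the roles of $a$ and $H$, we obtain likewise
\[
\int_{s<t_1<\dots<t_k<u}(\Delta_1\cdots\Delta_{k-1})^{-\gamma}\Delta_k^{-H}\prod_{i=1}^k\beta(t_i)\vd t_i\leq(C|\beta|_I)^k|I|^a.
\]
In $J_k$, one of the $k+1$ gaps is at least $|I|/(k+1)$. Replace this gap by its lower bound. The variables on its left and on its right can then be integrated separately, by the two preceding estimates. The powers of $|I|$ cancel, whether the gap is the first one, the last one or an inner one. Hence $J_k\leq(k+1)^2(C|\beta|_I)^k$, and it remains to increase $C$.
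\end{proof}

\subsection{An a priori estimate}

\begin{proposition}\label{prop:apriori}
There are constants $C_0$ and $\epsilon_0>0$ with the following property. Let $I=[s,u]$ satisfy $|\beta|_I\leq\epsilon_0$, and set
\[
\bar m=\sum_{j\geq0}C_0^{j+1}\cK^jm_0,\qquad
\bar v(r)=C_0(r-s)^{-a}+C_0\int_s^r(r-t)^{-\gamma}\bar m(t)\vd t,
\]
so that $\beta\bar v=\bar m$. Then $\int_I\bar m\leq C|I|^H$. Every solution on $I$, and every classical solution on $I$, satisfies
\[
\EE_s|\dd\psi_r|\leq\bar m(r)\vd r\qquad\text{and}\qquad \EE_s|f(X_r)|\leq\bar v(r)\|f\|_p,
\]
the latter for all Borel $f$ and all $r\in(s,u)$ with $\bar v(r)<\infty$.
\end{proposition}

An interval with $|\beta|_I\leq\epsilon_0$ will be called \emph{short}. We take $\epsilon_0$ so small that $C_0C\epsilon_0\leq1/2$, where $C$ is the constant of Lemma \ref{lem:time}. The proof requires a lemma on integrands that are not adapted.

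\begin{lemma}\label{lem:proj}
Let $\psi$ be continuous and adapted, and assume that $m(\dd t)=\EE|\dd\psi_t|$ is a finite measure on $[s,u]$. Let $G$ be a bounded continuous process such that $|\EE_tG_t|\leq\kappa(t)$ for each $t\in(s,u)$, with $\kappa$ deterministic and Borel. If $\kappa$ is continuous on $(s,u)$, or if $m$ is absolutely continuous, then
\[
\Big|\EE\int_s^uG_t\cdot\dd\psi_t\Big|\leq\int_s^u\kappa\vd m.
\]
\end{lemma}

\begin{proof}
We may assume that $\kappa\leq\sup|G|$, with equality at $u$. Let $t^+$ be the minimum of $u$ and of the first point of the grid $h(\mathbb Z+y)$ after $t$. Conditioning each cell at its right end gives
\[
\Big|\EE\int_s^uG_{t^+}\cdot\dd\psi_t\Big|\leq\int_s^u\kappa(t^+)\,m(\dd t).
\]
The average of $\kappa(t^+)$ over $y\in[0,1]$ is $h^{-1}\int_t^{t+h}\kappa(r\wedge u)\vd r$. As $h\to0$, it tends to $\kappa(t)$ for $m$-almost every $t$. We conclude by dominated convergence on both sides.
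\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
The bound on $\int\bar m$ comes from Lemma \ref{lem:time}. Replacing $\PP$ by $\PP(\,\cdot\mid A)$ with $A\in\cF_s$ does not change $\EE_t$ for $t\geq s$. It is thus enough to bound plain expectations.

Let $\tilde\psi$ be $\psi$ stopped when its variation after $s$ reaches a level $M$. Put $\tilde X=\tilde\psi+B$ and $m(\dd t)=\EE|\dd\tilde\psi_t|$. For $f\in C^1_b$ and $0<h\leq r-s$,
\begin{equation}\label{eq:chain}
f(\tilde X_r)=f(\tilde\psi_{r-h}+B_r)+\int_{r-h}^r\nabla f(\tilde\psi_t+B_r)\cdot\dd\tilde\psi_t.
\end{equation}
Proposition \ref{prop:gauss} with $k=1$ and $\Phi=1$, together with Lemma \ref{lem:proj}, gives
\begin{equation}\label{eq:v}
|\EE f(\tilde X_r)|\leq v(r)\|f\|_p,\qquad
v(r)=C_0\inf_{0<h\leq r-s}\Big(h^{-a}+\int_{r-h}^r(r-t)^{-\gamma}m(\dd t)\Big).
\end{equation}
The same argument applies with the finite exponent $Hd/a$ in place of $p$. So, whenever $v(r)<\infty$, the variable $\tilde X_r$ has a density and \eqref{eq:v} extends to Borel functions.

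Let $m^*$ be the maximal function of $m$. The integral in \eqref{eq:v} is at most $Ch^{1-\gamma}m^*(r)$. The choice $h=\min(r-s,\,m^*(r)^{-1/(1-H)})$ yields
\[
v(r)\leq C(r-s)^{-a}+Cm^*(r)^{a/(1-H)}.
\]
By Theorem \ref{app:hls}(b) and \eqref{eq:rho}, $v\in L^{\rho^*}(I)$. Hence $\beta v\in L^\rho(I)$.

We claim that $m(\dd r)\leq\beta(r)v(r)\vd r$. For a classical solution this is \eqref{eq:v} with $f=|b_r|$. For a solution, the lower semicontinuity of the variation and Fatou's lemma give, for each interval $J\subset I$,
\[
m(J)\leq\sup_n\EE\int_J|b^n_r(\tilde X_r)|\vd r\leq\int_J\beta v.
\]
Thus $m$ has a density in $L^\rho(I)$, still denoted by $m$. Taking $h=r-s$ in \eqref{eq:v}, we find $m\leq C_0m_0+C_0\cK m$. The operator $C_0\cK$ is positive and has norm at most $1/2$ on $L^\rho(I)$. By iteration $m\leq\bar m$, and then $v\leq\bar v$. These bounds do not depend on $M$, and we let $M\to\infty$.
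\end{proof}

\begin{corollary}\label{cor}
Let $X$ be a solution or a classical solution.
\begin{itemize}
\item[\rm(a)] For all $s<u$ and $l,k\geq1$, with $C$ depending also on $|\beta|_{[0,T]}$,
\[
\EE_s\int_s^u|b^l_r(X_r)|\vd r\leq C(u-s)^H,\qquad
\EE\Big(\int_s^u|b^l_r(X_r)|\vd r\Big)^k\leq k!\,C^k(u-s)^{kH}.
\]
The same bounds hold for $X^n$, uniformly in $n$.
\item[\rm(b)] If $b$ is a function, the two notions of Definition \ref{def} coincide.
\item[\rm(c)] For every bounded continuous process $G$, adapted or not,
\[
\EE\int_s^uG_t\cdot b^l_t(X_t)\vd t\xrightarrow[l\to\infty]{}\EE\int_s^uG_t\cdot\dd\psi_t.
\]
\end{itemize}
\end{corollary}

\begin{proof}
(a) Cut $[s,u]$ into a bounded number of short intervals and use $\beta\bar v=\bar m$. For the moments, write the $k$-th power as $k!$ times an integral over ordered times and condition successively. The process $X^n$ is a classical solution for a drift with the same bound $\beta$.

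(b) It suffices to see that $\EE\int|b^l_r-b_r|(X_r)\vd r\to0$ on short intervals, under either notion. For $p<\infty$ this quantity is at most $\int\bar v(r)\|b_r^l-b_r\|_p\vd r$, which tends to zero by dominated convergence. For $p=\infty$, use that $b^l_r\to b_r$ almost everywhere, that $X_r$ has a density for almost every $r$, and the domination by $2\beta$.

(c) If $G$ is a step process with deterministic jump times, this follows from Definition \ref{def} and the $L^2$ bound in (a). The same bound allows us to approximate a continuous $G$ by step processes.
\end{proof}

\subsection{Asymptotic development of the likelihood}

We compare the path $\psi_u+B$ with the path $\psi_s+B$, in which the drift has been switched off during the step $I=[s,u]$. Let $b^{n,j}$ be the $j$-th coordinate of $b^n$. The \emph{likelihood truncated at order $N$} is
\begin{multline}\label{eq:Z}
Z^n_N=1+\sum_{k=1}^{N-1}\ \sum_{j_1,\dots,j_k=1}^d\ \int_{s<t_1<\dots<t_k<u}
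\prod_{i=1}^kb^{n,j_i}_{t_i}(\psi_s+B_{t_i})\\
\times\partial_{z_1^{j_1}}\cdots\partial_{z_k^{j_k}}\cE(0)\vd t_1\cdots\dd t_k,
\end{multline}
where $\cE$ is given by \eqref{eq:E} for the times $t_1,\dots,t_k$. By \eqref{eq:gauss}, the term of order $k$ has $L^1$ norm at most $C_kJ_k$. Note that $Z^n_N$ depends on the solution only through $\psi_s$ and $B$.

A functional $\Psi$ of the path is called \emph{smooth} if $y\mapsto\Psi(y+w)$ is $C^\infty$, and each of its derivatives is bounded uniformly in $(\omega,w)$. We write $\partial\Psi(w)$ for its gradient at $y=0$.

\begin{theorem}\label{thm:dev}
Let $I=[s,u]$ be short and $N\geq1$. There is a sequence $\epsilon_n\to0$, depending on $\beta$, $I$ and $N$, such that for every solution on $I$ and every smooth test functional $\Phi$,
\begin{equation}\label{eq:dev}
\Big|\EE\,\Phi(\psi_u+B)-\EE\big[Z^n_N\,\Phi(\psi_s+B)\big]\Big|\leq C_N|\beta|_I^N+\epsilon_n.
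\end{equation}
The same inequality holds if $\psi+B$ solves on $I$ the equation with drift $b^n$.
\end{theorem}

\begin{remark}
The right-hand side involves no derivative of $\Phi$. For $b=\theta\delta_0$, $Z^n_N$ is a polynomial in $\theta$. For the skew Brownian motion, the term of order one formally contributes to the density of $X_\Delta$ the quantity
\[
\theta\int_0^\Delta g_t(x)\frac{y}{\Delta-t}\,g_{\Delta-t}(y)\vd t=\theta\sgn(y)g_\Delta(|x|+|y|).
\]
In this sense \eqref{eq:Z} extends \eqref{eq:sbm}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:dev}]
\emph{Step 1: a pathwise development.} Put $\cL^n_t\Psi(w)=b^n_t(w_t)\cdot\partial\Psi(w)$. For integers $n_1,\dots,n_{N-1}\geq n$ to be chosen, define the smooth functionals
\[
\Psi^0_t=\Phi,\qquad \Psi^k_t=\int_t^u\cL^{n_k}_r\Psi^{k-1}_r\vd r,
\]
and the numbers
\[
R_k=\EE\int_s^u\partial\Psi^k_t(\psi_t+B)\cdot\dd\psi_t.
\]
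The integrands are bounded and continuous in $t$. By the ordinary chain rule,
\[
\EE\,\Phi(\psi_u+B)=\EE\,\Phi(\psi_s+B)+R_0.
\]
Apply the chain rule to $t\mapsto\cL^{n_k}_r\Psi_r^{k-1}(\psi_t+B)$ on $[s,r]$, and integrate in $r$. By Fubini's theorem,
\[
\EE\int_s^ub^{n_k}_r(X_r)\cdot\partial\Psi^{k-1}_r(\psi_r+B)\vd r=\EE\,\Psi^k_s(\psi_s+B)+R_k.
\]
Once $n_1,\dots,n_{k-1}$ are fixed, Corollary \ref{cor}(c) lets us choose $n_k\geq n$ so that the left-hand side is within $1/n$ of $R_{k-1}$. For the equation with drift $b^n$ we take $n_k=n$, and there is no error. In both cases
\begin{equation}\label{eq:step1}
\Big|\EE\,\Phi(\psi_u+B)-\sum_{k=0}^{N-1}\EE\,\Psi^k_s(\psi_s+B)\Big|\leq|R_{N-1}|+\frac Nn.
\end{equation}
The $n_k$ depend on $\Phi$ and on the solution, but the estimates below do not depend on the $n_k$.

By induction on $k$, $\Psi^k_t(w)$ is the integral over $t<t_1<\dots<t_k<u$ of
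\begin{equation}\label{eq:iter}
\sum_{j_1,\dots,j_k}\partial_{z_1^{j_1}}\cdots\partial_{z_k^{j_k}}\Big[\prod_{i=1}^kf_i^{j_i}(z_0+\dots+z_{i-1}+w_{t_i})\ \Phi(z_0+\dots+z_k+w)\Big]_{z=0},
\end{equation}
where $f_i=b_{t_i}^{n_{k+1-i}}$. Indeed, $z_i$ shifts exactly the factors that stand to the right of the $i$-th one. To obtain $\partial\Psi^k_t$, one applies in addition $\nabla_{z_0}$. Thus each gap receives at most one derivative.

\emph{Step 2: the remainder.} Use Proposition \ref{prop:gauss} with initial time $t_0=t$ and $Y=\psi_t$. It gives $|\EE_t\partial\Psi_t^{N-1}(\psi_t+B)|\leq\kappa(t)$, where
\[
\kappa(t)=C_N\int_{t<t_1<\dots<t_{N-1}<u}(u-t_{N-1})^{-H}\prod_{i=1}^{N-1}\beta(t_i)(t_i-t_{i-1})^{-\gamma}\vd t_i.
\]
By Lemma \ref{lem:proj}, Proposition \ref{prop:apriori} and Lemma \ref{lem:time},
\[
|R_{N-1}|\leq\int_I\kappa\,\bar m=C_N\sum_{j\geq0}C_0^{j+1}J_{N+j}\leq C'_N|\beta|_I^N.
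\]

\emph{Step 3: the coefficients.} In $\EE\,\Psi^k_s(\psi_s+B)$ we replace the $f_i$ by $b^n_{t_i}$, one at a time. For fixed times, Proposition \ref{prop:gauss} bounds the error by $C_k$ times the integrand of $J_k$. There is a second bound. By \eqref{eq:div}, $b^n_{t_i}-f_i$ is a sum of derivatives $\partial_jc_j$ with $\|c_j\|_p\leq Cn^{-1/2}\beta(t_i)$. Differentiating the $i$-th factor alone in \eqref{eq:iter} amounts to applying $\partial_{z_{i-1}^j}-\partial_{z_i^j}$ to the whole bracket. So the first bound may be multiplied by $Cn^{-1/2}(\Delta_{i-1}^{-H}+\Delta_i^{-H})$.

The total error is therefore at most $C_k$ times the integral defining $J_k$ with the additional weight
\[
\min\big(1,\ n^{-1/2}\max_i\Delta_i^{-H}\big).
\]
This tends to zero by dominated convergence, and depends neither on $\Phi$ nor on the solution. After the replacement, the sum in \eqref{eq:step1} equals $\EE[Z^n_N\Phi(\psi_s+B)]$ by \eqref{eq:ibp}.
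\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: uniqueness]
Let $X=\psi+B$ be a solution, and construct $X^n$ from the same $B$. Fix times $r_1,\dots,r_l$ and a smooth compactly supported function $F$ with $|F|\leq1$. Write $F(X)=F(X_{r_1},\dots,X_{r_l})$. Fix an integer $N>q$, and a grid $0=s_0<\dots<s_M=T$ which contains the $r_j$ and whose cells $I_i=[s_i,s_{i+1}]$ are short.

Let $X^{n,i}$ coincide with $X$ on $[0,s_i]$ and solve the equation with drift $b^n$ afterwards. Then $X^{n,0}=X^n$ and $X^{n,M}=X$. Consider one cell $[s,u]=I_i$. For $w\in C([u,T];\RR^d)$, let $y$ solve
\[
y_r=w_r+\int_u^rb^n_t(y_t)\vd t,\qquad u\leq r\leq T.
\]
Let $\Phi(w)$ be the value of $F$ when its $j$-th argument is $X_{r_j}$ if $r_j\leq s$, and $y_{r_j}$ if $r_j\geq u$. This is a test functional, and it is smooth by Gronwall's lemma. With $\tilde\psi=X^{n,i}-B$ we have
\[
F(X^{n,i+1})=\Phi(\psi_u+B),\qquad F(X^{n,i})=\Phi(\tilde\psi_u+B),\qquad\tilde\psi_s=\psi_s.
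\]
Theorem \ref{thm:dev} applies to $\psi$ and to $\tilde\psi$ with the same $Z^n_N$. Summing over the cells,
\[
\limsup_{n\to\infty}\ \sup_F|\EE F(X)-\EE F(X^n)|
\leq2C_N\sum_i|\beta|_{I_i}^N
\leq2C_N|\beta|_{[0,T]}^q\max_i|\beta|_{I_i}^{N-q}.
\]
The left-hand side does not depend on the grid, and the right-hand side tends to zero with the mesh. Hence the finite dimensional distributions of $X^n$ converge in total variation to those of $X$. The law of $X^n$ depends only on $x$, $b$ and $H$, so the law of $X$ is unique. By Definition \ref{def}, $B=X-\psi$ is a limit in probability of fixed functionals of $X$. The law of $(X,B)$ is thus unique as well.
\end{proof}

\subsection{Construction of a solution}

Existence is known in most of our cases \cite{blm,bg}. The following argument covers all of them, including time dependent measures.

\begin{proof}[Proof of Theorem \ref{thm:main}: existence]
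Put $\psi^n=X^n-B$. By Corollary \ref{cor}(a) and Kolmogorov's criterion, the sequence $(\psi^n,B)$ is tight. Let $(\psi,B)$ be a limit point in law, with its natural filtration. The variation of $\psi$ has finite mean, by lower semicontinuity. The independence of $B^{(s)}$ from the past passes to the limit. Indeed, the law of $B$ is fixed, so bounded Borel functions of $B$ can be approximated in $L^1$ by continuous ones, uniformly in $n$.

To identify $\psi$, let $c=b^n-b^l$ with $n\geq l$. We claim that
\[
\eta_l:=\sup_{n\geq l}\ \sup_{s<u}\Big\|\EE_s\int_s^uc_r(X^n_r)\vd r\Big\|_{L^\infty(\PP)}\xrightarrow[l\to\infty]{}0.
\]
Fix a grid of mesh at most $h$ with short cells. The incomplete cells at the ends of $[s,u]$ contribute at most $Ch^H$, by Corollary \ref{cor}(a). On a complete cell $[s',u']$, apply the chain rule \eqref{eq:chain} from $s'$ to $r$, then \eqref{eq:div} and Propositions \ref{prop:gauss} and \ref{prop:apriori}. With $e_l(t)=\min(1,l^{-1/2}t^{-H})$, this gives
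\[
|\EE_{s'}c_r(X^n_r)|\leq C\beta(r)\Big(\frac{e_l(r-s')}{(r-s')^{a}}+\int_{s'}^r\frac{e_l(r-t)}{(r-t)^{\gamma}}\,\bar m(t)\vd t\Big).
\]
The integral of the right-hand side over the cell tends to zero, by dominated convergence. Thus $\limsup_l\eta_l\leq Ch^H$ for every $h$, which proves the claim. Consequently
\[
\EE\Big|\int_0^tc_r(X^n_r)\vd r\Big|^2=2\,\EE\int_0^tc_s(X_s^n)\cdot\EE_s\Big[\int_s^tc_r(X^n_r)\vd r\Big]\vd s\leq C\eta_l.
\]
Let $n\to\infty$ along the subsequence and put $X=\psi+B$. We get
\[
\EE\Big|\psi_t-x-\int_0^tb^l_r(X_r)\vd r\Big|^2\leq C\eta_l,
\]
so $X$ is a solution. By uniqueness, the whole sequence $X^n$ converges in law.
\end{proof}

\section{An example of application: the skew fractional Brownian motion}

Let $H<1/(d+1)$, $b=\theta\delta_0$ and $x=0$. To lighten the notation we take $T=1$. By Theorem \ref{thm:main} with $p=1$ and $q=\infty$, equation \eqref{eq:skew} defines a unique law $\PP_\theta$ on $C([0,1];\RR^d)$. The process
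\[
\ell_t=\lim_{n\to\infty}\int_0^tg_{1/n}(X_r)\vd r\qquad\text{(in probability)}
\]
is continuous and non-decreasing, and $\dd\ell$ is carried by the zero set of $X$. For $\theta=0$ it is the usual local time of the fBm. We may now ask for the fBm the question that \cite{lmt} asks for the Brownian motion: can one tell from one trajectory whether it is skew?

\begin{theorem}\label{thm:dich}
Let $H<1/(d+1)$.
\begin{itemize}
\item[\rm(a)] If $H<1/(d+2)$, all the laws $\PP_\theta$, $\theta\in\RR^d$, are equivalent.
\item[\rm(b)] If $H\geq1/(d+2)$, they are mutually singular, and the estimator \eqref{eq:est} below converges in probability to $\theta$.
\end{itemize}
\end{theorem}

Both parts use the bound
\begin{equation}\label{eq:dens}
\EE_s|f(X_r)|\leq C_\theta(r-s)^{-Hd}\|f\|_1,\qquad 0\le s<r<1,
\end{equation}
which holds for $X$, and for $X^n$ uniformly in $n$. Indeed, here $a=Hd$, $\beta=|\theta|$, and $\cK^jm_0(r)\leq(C|\theta|(r-s)^{1-\gamma})^jm_0(r)$. Proposition \ref{prop:apriori} then gives \eqref{eq:dens} when $r-s$ is at most some $h_0>0$. For larger $r-s$, condition first at time $r-h_0$.

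As in Corollary \ref{cor}, \eqref{eq:dens} implies $\EE(\ell_u-\ell_s)^k\leq C_{k,\theta}(u-s)^{k(1-Hd)}$. Since $1-Hd>H$, the process $\ell$ is almost surely H\"older continuous of order $H$.

\subsection{When are the laws equivalent?}

For a finite positive measure $\mu$ on $[0,1]$, define its energy
\[
\mathcal I(\mu)=\iint|t-s|^{-2H}\mu(\dd s)\mu(\dd t).
\]

\begin{proof}[Proof of Theorem \ref{thm:dich}(a)]
Let $\PP^n_\theta$ be the law of $X^n$, and $\mu_n(\dd r)=g_{1/n}(w_r)\vd r$, where $w$ is the canonical path. By \eqref{eq:dens}, the mean of $\mathcal I(\mu_n)$, under $\PP^n_\theta$ as well as under $\PP_0$, is at most
\[
C_\theta\iint_{0<s<t<1}s^{-Hd}(t-s)^{-H(d+2)}\vd s\vd t<\infty.
\]
By Theorems \ref{app:fbm}(b) and \ref{app:gir}(a), the relative entropies $\Ent(\PP^n_\theta\mid\PP_0)$ and $\Ent(\PP_0\mid\PP^n_\theta)$ are bounded in $n$. Relative entropy is jointly lower semicontinuous for weak convergence, and $\PP^n_\theta\to\PP_\theta$ by Theorem \ref{thm:main}. Both entropies between $\PP_\theta$ and $\PP_0$ are thus finite.
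\end{proof}

\subsection{Can the skewness be read from one trajectory?}

The information on $\theta$ is produced on the zero set of $X$. The next proposition will show that it is infinite.

\begin{proposition}\label{prop:energy}
Let $1/(d+2)\leq H<1/(d+1)$. Almost surely, every non-zero finite positive measure $\mu$ carried by $\{t\in[0,1):X_t=0\}$ has $\mathcal I(\mu)=\infty$.
\end{proposition}

\begin{proof}
Let $r^{(j)}=2^{-j}\lfloor2^jr\rfloor$. For fixed $r$, consider the Gaussian vectors
\[
\zeta_j(r)=2^{jH}(B_r-B_{r^{(j)}}),\qquad j=1,\dots,N.
\]
For $h'\leq h$, the covariance of a coordinate of $B_r-B_{r-h}$ with the same coordinate of $B_r-B_{r-h'}$ is $\frac12(h^{2H}+h'^{2H}-(h-h')^{2H})$. As $H<1/2$, it lies in $[0,h'^{2H}]$. The covariances of $\zeta_j$ and $\zeta_{j'}$ are therefore at most $2^{-H|j-j'|}$, and the covariance matrix of $(\zeta_j)_{j\leq N}$ has operator norm bounded uniformly in $r$ and $N$. By comparison with a $\chi^2$ variable, there is $R$ such that
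\[
\PP\Big(\sum_{j\leq N}|\zeta_j(r)|^2>R^2N/2\Big)\leq8^{-N}.
\]
Apply this to the $4^N$ dyadic points of generation $2N$, and use the Borel--Cantelli lemma. Almost surely, for $N$ large and for all $r\in[0,1)$, at least half of the indices $j\leq N$ satisfy $|B_{r^{(2N)}}-B_{r^{(j)}}|\leq R2^{-jH}$.

The path $B$ is H\"older continuous of order $H/2$, and $\ell$ of order $H$. Hence there is a random integer $K$, not depending on $N$ or $r$, such that $|X_{r^{(j)}}|\leq K2^{-jH}$ for these indices whenever $X_r=0$.

For an integer $k$, let $\cG_j^k$ be the set of dyadic intervals $[t,t+2^{-j})$ in $[0,1)$ with $|X_t|\leq k2^{-jH}$. By \eqref{eq:dens}, and since $1-Hd\leq2H$,
\[
\EE\,\#\cG^k_j\leq C_{k,\theta}2^{j(1-Hd)}\leq C_{k,\theta}2^{2jH}.
\]
Put $S_N^k=\sum_{j\leq N}2^{-2jH}\#\cG_j^k$. By Fatou's lemma, almost surely $\liminf_NS^k_N/N<\infty$ for every $k$. For $\mu$ as in the statement and $N$ large, the Cauchy--Schwarz inequality gives
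\[
\Big(\frac N2\mu([0,1))\Big)^2\leq\Big(\sum_{j\leq N}\sum_{J\in\cG^K_j}\mu(J)\Big)^2
\leq S^K_N\sum_{j\leq N}2^{2jH}\sum_{J\in\cG_j^K}\mu(J)^2\leq C\,S_N^K\,\mathcal I(\mu).
\]
The left-hand side grows like $N^2$, while $S^K_N=O(N)$ along a subsequence. Hence $\mathcal I(\mu)=\infty$.
\end{proof}

Like the explicit estimator of \cite{lmt}, ours is the ratio of a score to an observed information. Put $\nu=1/2-H>0$ and
\[
Y_t=\int_0^ts^\nu(t-s)^\nu\vd X_s,\qquad \lambda_r=\nu\int_0^rs^\nu(r-s)^{\nu-1}\vd\ell_s,
\]
the first integral being defined by parts. Both are adapted functionals of $X$. We set
\begin{equation}\label{eq:est}
\widehat\theta_n=\frac1{V_n}\int_0^1(\lambda_r\wedge n)\vd Y_r,\qquad V_n=\int_0^1(\lambda_r\wedge n)\lambda_r\vd r.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:dich}(b)]
We first check that $\ell_1>0$ almost surely. On $\{\ell_1=0\}$ we have $X=B$, so the local time $L_1$ of $B$ at the origin vanishes. By scaling, $\PP(L_t>0)$ does not depend on $t$, and it is positive since $\EE L_t>0$. It thus equals $\PP(L_t>0\text{ for all }t>0)$. The filtration of $B$ is Brownian, so this probability is $1$ by Blumenthal's law.

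Consequently, for some random $\eta>0$, the restriction $\mu$ of $\dd\ell$ to $[\eta,1-\eta]$ is not zero. For $s\le t$ in this interval,
\[
\int_t^1(r-s)^{\nu-1}(r-t)^{\nu-1}\vd r\geq\int_t^1(r-s)^{-1-2H}\vd r\geq c_\eta(t-s)^{-2H}.
\]
Hence $\int_0^1\lambda_r^2\vd r\geq c'_\eta\mathcal I(\mu)=\infty$, by Proposition \ref{prop:energy}. By Fubini's theorem $\lambda$ is integrable. So $0<V_n<\infty$, and $V_n\to\infty$ almost surely.

By Fubini's theorem again, $Y_t=M_t+\theta\int_0^t\lambda_r\vd r$, with $M$ as in Theorem \ref{app:gir}(b). The increments of $M$ after $s$ belong to the Gaussian space of $B^{(s)}$, so $M$ is an $(\cF_t)$-martingale. Thus
\[
\widehat\theta_n-\theta=\frac1{V_n}\int_0^1(\lambda_r\wedge n)\vd M_r,
\]
and each coordinate of the stochastic integral has bracket at most $CV_n$. By a time change, this coordinate is bounded by $\sup_{t\leq CV_n}|W^n_t|$ for some Brownian motion $W^n$. The variable $\sup_{v\geq A}v^{-1}\sup_{t\leq Cv}|W^n_t|$ has a law that does not depend on $n$, and it tends to zero as $A\to\infty$. Therefore $\widehat\theta_n\to\theta$ in probability.

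Finally, let $\theta\neq\theta'$. The local time and the stochastic integrals in \eqref{eq:est} are limits in probability, under $\PP_\theta$ and under $\PP_{\theta'}$, of the same functionals of the path. They thus have common versions. Along a subsequence, $\widehat\theta_n$ converges $\PP_\theta$-almost surely to $\theta$ and $\PP_{\theta'}$-almost surely to $\theta'$. The two laws are singular.
\end{proof}

\section{Conclusion}

For integrable and measure-valued drifts, equation \eqref{eq:sde} is unique in law in the whole subcritical region, and on the critical line when $p$ and $q$ are finite. A likelihood on the path space is not needed, and Theorem \ref{thm:dich} shows that there may be none. It is enough to know the likelihood of one step up to a finite order.

We have not treated the critical cases with $p=\infty$ or $q=\infty$. The second one contains the skew Brownian motion itself, for which the size of $\theta$ matters \cite{hs}. We make no claim about pathwise uniqueness. Nor do we consider distributions that are not measures, so Theorem \ref{thm:main} does not contain all of \cite{bm}. On the statistical side, the estimator \eqref{eq:est} uses the whole trajectory. For $n$ discrete observations and $H>1/(d+2)$, scaling suggests the rate $n^{((d+2)H-1)/2}$, which is the rate $n^{1/4}$ of \cite{lmt} when $d=1$ and $H=1/2$. We have not proved this.

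\section{Appendix}

We collect the known results used above, in the form in which we need them. We denote by $\cH$ the Cameron--Martin space of the fBm on $[0,T]$. The first theorem follows from the moving average, harmonizable and Volterra representations.

\begin{theorem}[see \cite{picard}]\label{app:fbm}
Let $B$ be a real fBm. Its filtration is that of a Brownian motion. Moreover:
\begin{itemize}
\item[\rm(a)] $\Var(B_t\mid\cF^B_s)\geq c_H(t-s)^{2H}$ for $s<t$.
\item[\rm(b)] If $f$ is bounded and supported in $[0,T]$, then
\[
\Big\|\int_0^\cdot f(r)\vd r\Big\|_\cH^2\leq C_H\int_\RR|\xi|^{2H-1}|\widehat f(\xi)|^2\vd\xi.
\]
For $H<1/2$, the right-hand side equals $C'_H\iint|t-s|^{-2H}f(s)f(t)\vd s\vd t$.
\end{itemize}
\end{theorem}

\begin{theorem}[see \cite{no,nvv}]\label{app:gir}
Let $H<1/2$, and let $P$ be the law of the fBm $B$ in $\RR^d$.
\begin{itemize}
\item[\rm(a)] Let $c$ be a bounded Lipschitz vector field, $Q$ the law of the solution of $X=\int_0^\cdot c(X_r)\vd r+B$, and $A(w)=\frac12\|\int_0^\cdot c(w_r)\vd r\|^2_\cH$. Then $P$ and $Q$ are equivalent, and Girsanov's formula gives $\Ent(Q\mid P)=\int A\vd Q$ and $\Ent(P\mid Q)=\int A\vd P$.
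\item[\rm(b)] The process $M_t=\int_0^ts^{1/2-H}(t-s)^{1/2-H}\vd B_s$ is a continuous Gaussian martingale in the filtration of $B$. Each coordinate has bracket $c_Ht^{2-2H}$.
\end{itemize}
\end{theorem}

\begin{theorem}[Hardy--Littlewood; see Chapters I and V of \cite{stein}]\label{app:hls}
\hfill
\begin{itemize}
\item[\rm(a)] If $1<\rho<q<\infty$ and $1/\rho^*=1/\rho-1/q$, convolution with $|t|^{1/q-1}$ is bounded from $L^\rho(\RR)$ to $L^{\rho^*}(\RR)$.
\item[\rm(b)] If $m$ is a finite positive measure on $\RR$ and $m^*(r)=\sup_{h>0}h^{-1}m([r-h,r+h])$, the set $\{m^*>y\}$ has Lebesgue measure at most $Cm(\RR)/y$.
\end{itemize}
\end{theorem}

\end{document}
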